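\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\af}{\alpha}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\CA}{$C^*$-algebra}

\title{Strong Orbit Equivalence and the \CA s of Topological Full Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

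\maketitle

\begin{abstract}
We study the isomorphism problem for the group \CA s of topological full groups of Cantor minimal systems. We prove that strongly orbit equivalent systems have full groups with isomorphic \CA s, and that the same holds for the commutator subgroups. Conversely, either \CA\ determines the dimension group of the system, with its order unit up to an infinitesimal. For systems without infinitesimals, the algebras are therefore classified by strong orbit equivalence. It also follows that none of these groups is determined by its \CA.
\end{abstract}

\section{Introduction}

The topological full group $[[\phi]]$ of a minimal homeomorphism $\phi$ of the Cantor set consists of the homeomorphisms which are locally powers of $\phi.$ Giordano, Putnam and Skau (\cite{GPS2}) showed that this group determines $\phi$ up to flip conjugacy, and so does its commutator subgroup $[[\phi]]'$ (\cite{BM}). The group $[[\phi]]'$ is simple, and it is finitely generated when $\phi$ is a subshift (\cite{M}). Juschenko and Monod (\cite{JM}) proved that it is amenable. These were the first infinite finitely generated simple amenable groups.

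Thus the group $[[\phi]]'$ remembers all of the dynamics, while by Connes' theorem (\cite{Co}) its von Neumann algebra remembers none of it. The group \CA\ lies in between. Some amenable groups can be recovered from their \CA s (see, for example, \cite{ER}; see \cite{CHS} for a recent account of this rigidity problem). For full groups the problem takes the following form.

\medskip
{\bf P1}\,\,\, Let $\phi$ and $\psi$ be minimal homeomorphisms of the Cantor set. When is $C^*([[\phi]])$ isomorphic to $C^*([[\psi]]),$ and when is $C^*([[\phi]]')$ isomorphic to $C^*([[\psi]]')$? In particular, do these \CA s determine the groups?
\medskip

These algebras are quasidiagonal (\cite{CDE}), and their traces were recently described by Dudko and Medynets (\cite{DM}). The work closest to {\bf P1} is that of Scarparo (\cite{Sc}), who found a subquotient of $C^*([[\phi]]')$ which is stably isomorphic to the crossed product $C(X)\rtimes_\phi\Z.$ We know of no earlier isomorphism between these algebras for systems which are not flip conjugate. Note that they are not simple, so the classification of simple amenable \CA s does not apply.

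We show that the relevant relation is strong orbit equivalence. In Section 3 we prove that it implies both isomorphisms in {\bf P1} (Theorem \ref{TM}). In Section 4 we prove that either isomorphism implies that the dimension groups are order isomorphic, with order units which agree up to an infinitesimal (Theorem \ref{TC}). This answers the second question in {\bf P1} in the negative for every $\phi.$ It answers the first question completely when $\phi$ has no nonzero infinitesimals, and in some other cases (Theorem \ref{TF}). For general $\phi$ we do not determine how much of the infinitesimal part of the order unit is remembered.

The main idea is taken from Lin's proof (\cite[Lemma 2.12 and Theorem 3.4]{Lin}) that certain crossed products by Rokhlin automorphisms have tracial rank zero. A unitary which obstructs an approximation at one place is divided into small pieces and spread along a tall tower. This idea goes back to Berg (\cite{Be}), and was also used by Putnam (\cite{Pu}) and Kishimoto (\cite{K}). In a crossed product the floors of a tower are orthogonal, so the total error is the largest of the small errors. In the \CA\ of a full group, different floors give commuting subalgebras instead. The errors then add up, and their sum is not small in norm. We show that the sum is small outside a projection which has small trace in every irreducible representation of a suitable finite group. We then place this projection under the base of a second Rokhlin tower and spread the remaining error once more.

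Some other ingredients have antecedents. Slowly varying products along an orbit appear, in Hilbert space norm, in \cite{JM} and \cite{JNS}. Averaging elements with orthogonal translates over a F\o lner set is familiar from work on equivariant property (SI) (see \cite{Sz}), and shifting a discretized path is familiar from \cite{V}. Replacing $\phi$ by a nearby homeomorphism is in the spirit of \cite{GM} and \cite{LM}.

\section{Preliminaries}

The following conventions are used throughout.

\medskip
(i) All groups are discrete. We regard a group $H$ as a set of unitaries in its full \CA\ $C^*(H).$ If $H_0\subset H$ is a subgroup, then $C^*(H_0)\subset C^*(H).$ The commutator subgroup is $H'.$ We write $\rho_1\prec\rho_2$ if the unitary representation $\rho_1$ is weakly contained in $\rho_2.$ For elements of a \CA, $a\approx_\ep b$ means $\|a-b\|\le\ep.$

\medskip
(ii) A Cantor minimal system $(X,\phi)$ is a minimal homeomorphism $\phi$ of a Cantor set $X.$ The group $[[\phi]]$ consists of the homeomorphisms $g$ of the form
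$$
g(y)=\phi^{n_g(y)}(y),
$$
where $n_g:X\to\Z$ is continuous. Put $|g|=\max|n_g|.$ Then $|g^{-1}|=|g|.$ A homeomorphism is supported in $Z$ if it is the identity outside $Z.$

\medskip
(iii) Put $A_\phi=C(X)\rtimes_\phi\Z.$ It is simple, and its tracial states are given by the invariant probability measures. Its ordered $K_0$-group is the dimension group
$$
K^0(X,\phi)=C(X,\Z)/\{f-f\circ\phi: f\in C(X,\Z)\},
$$
with order unit $[1_X].$ A nonzero class is positive if and only if its integral is strictly positive for every invariant probability measure. The classes all of whose integrals vanish form the subgroup $\Inf(X,\phi)$ of infinitesimals, which depends only on the order structure (see \cite{HPS} and \cite{GPS1}).

\medskip
(iv) Two systems are orbit equivalent if there is a homeomorphism which carries orbits onto orbits. They are strongly orbit equivalent if, in addition, each of the two orbit cocycles has at most one point of discontinuity.

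\begin{thm}[{\cite[Theorems 2.1 and 2.2]{GPS1}}]\label{GPS}
Two Cantor minimal systems are strongly orbit equivalent if and only if their dimension groups are isomorphic as ordered groups with order unit, and if and only if their crossed products are isomorphic. They are orbit equivalent if and only if the groups $K^0/\Inf$ are isomorphic as ordered groups with order unit.
\end{thm}

\begin{thm}\label{FG}
Let $(X,\phi)$ be a Cantor minimal system.

{\rm (1) (\cite{JM})} The group $[[\phi]]$ is amenable.

{\rm (2) (\cite{M})} The group $[[\phi]]'$ is simple. It is finitely generated if $\phi$ is a subshift.

{\rm (3)} For every nonempty clopen set $U,$ the group $G_U$ of all elements of $[[\phi]]'$ supported in $U$ is simple.
\end{thm}

\begin{proof}
Only (3) needs a comment. The elements of $[[\phi]]$ supported in $U$ form the full group of the first return map $\phi_U.$ By \cite[Section 4]{M}, $[[\phi]]'$ consists of the elements of index zero whose signature in $K^0(X,\phi)\otimes\Z/2\Z$ vanishes. The index is the net number of points of an orbit which are carried across a cut, so it is the same for $\phi$ and $\phi_U.$ The group of index zero elements is generated by involutions which exchange two disjoint clopen sets and fix the rest, and the signature of such an involution is the class of either set. Since the natural map $K^0(U,\phi_U)\to K^0(X,\phi)$ is an isomorphism, the signatures also agree. Hence $G_U=[[\phi_U]]',$ and (2) applies.
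\end{proof}

\begin{df}\label{DG}
Fix $x\in X.$ By \cite{HPS}, there is a nested sequence of Kakutani--Rokhlin partitions of $X$ which generates the topology and whose roofs (the unions of the top floors) decrease to $\{x\}.$ Let $\Gamma_n\subset[[\phi]]$ be the finite group which permutes the floors of each tower of the $n$-th partition, using the identifications given by $\phi$ inside the tower. Put
$$
\Gamma=\Gamma(\phi,x)=\bigcup_n\Gamma_n.
$$
Then $\Gamma'$ consists of the elements which, for all large $n,$ are even permutations in every tower. By minimality, the number of floors of each tower which lie in a given nonempty clopen set tends to infinity with $n,$ uniformly over the towers.
\end{df}

\begin{lem}\label{Ext}
{\rm (1)} Near each point $y\ne x,$ the map $\phi$ agrees with an element of $\Gamma.$

{\rm (2)} Let $U$ be clopen and let $\eta:U\to X$ be an injective map which agrees locally with elements of $\Gamma.$ Then $\eta$ extends to an element of $\Gamma.$ If $U\ne X,$ it extends to an element of $\Gamma'.$
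\end{lem}

\begin{proof}
For (1), note that $y$ is not in the $n$-th roof when $n$ is large. For (2), if $n$ is large, then $U$ is a union of floors and $\eta$ is a partial permutation of the floors of each tower. Complete it to a permutation. If $U\ne X,$ we may assume that each tower has two floors outside $U,$ and then the completion can be chosen even.
\end{proof}

The next lemma is implicit in the proof of \cite[Theorem 2.1]{GPS1}.

\begin{lem}\label{Model}
Suppose that $(X,\phi)$ and $(Y,\psi)$ are strongly orbit equivalent. After a conjugacy, and for a suitable point $x$ and suitable partitions, one has
$$
X=Y,\qquad \phi(x)=\psi(x)\quad\text{and}\quad \Gamma(\phi,x)=\Gamma(\psi,x).
$$
\end{lem}

\begin{proof}
Realize the systems as Vershik maps of properly ordered simple Bratteli diagrams $B_1$ and $B_2$ (\cite{HPS}). Take the maximal path as base point. Its image is the minimal path, and the group of \ref{DG} is the group which permutes initial segments of paths. This group depends only on the unordered diagram.

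By \ref{GPS}, after telescoping there is a diagram $C$ whose telescopings to the odd and to the even levels are $B_1$ and $B_2.$ Telescoping further, we may assume that any two vertices on consecutive levels of $C$ are joined by at least two edges. Then the maximal and the minimal path of $B_k$ have no common edge. Choose two infinite paths in $C$ with no common edge, the first through the vertices of the two maximal paths and the second through the vertices of the two minimal paths. The edges of $B_k$ between two vertices may be identified with the paths in $C$ between these vertices by any bijection. Choose the bijections so that the maximal and minimal paths become the two chosen paths. Now identify both path spaces with that of $C.$
\end{proof}

\begin{df}\label{DT}
Let $Z$ be a clopen neighborhood of $x.$ Denote by $\Hc(\phi,Z)$ the set of all homeomorphisms of $X$ which agree with $\phi$ outside $Z.$ For $\chi\in\Hc(\phi,Z)$ and $g\in[[\phi]],$ define a continuous map $g^\chi:X\to X$ by
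$$
g^\chi(y)=\chi^{n_g(y)}(y).
$$
\end{df}

\begin{lem}\label{Mult}
Let $S\subset[[\phi]]$ be finite. If $Z$ is small enough, then for all $\chi\in\Hc(\phi,Z)$ and $g,h\in S$ the map $g^\chi$ is a homeomorphism, $(gh)^\chi=g^\chi h^\chi,$ and $g^\chi=g$ whenever $g\in\Gamma.$
\end{lem}

\begin{proof}
We may assume that $S=S^{-1}.$ Since $\chi(Z)=\phi(Z),$ for each $j\in\Z$ the uniform distance between $\chi^j$ and $\phi^j$ tends to zero as $Z$ shrinks to $x,$ uniformly in $\chi.$ So for small $Z$ we have $n_g(h^\chi(y))=n_g(h(y))$ for all $y.$ As $n_{gh}(y)=n_g(h(y))+n_h(y),$ this gives $(gh)^\chi=g^\chi h^\chi.$ In particular $(g^{-1})^\chi$ is the inverse of $g^\chi.$ Finally, if $g\in\Gamma_n$ and $Z$ lies in the $n$-th roof, then $g^\chi=g.$
\end{proof}

\begin{df}
Let $Z$ be a nonempty clopen set. We say that $z\in\Gamma'$ is {\it balanced in} $Z$ if there are disjoint clopen sets $Z^+,Z^-\subset Z,$ an element $c\in\Gamma$ with $c(Z^+)=Z^-,$ and an element $z^+\in\Gamma'$ supported in $Z^+$ such that
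$$
(z^+)^2=1\quad\text{and}\quad z=z^+\cdot cz^+c^{-1}.
$$
\end{df}

\begin{lem}\label{Bal}
There is an absolute constant $r_0$ such that every $\gamma\in\Gamma'$ supported in a nonempty clopen set $Z$ is a product of $r_0$ elements which are balanced in $Z.$
\end{lem}

\begin{proof}
For large $n,$ the set $Z$ is a union of floors, each tower has at least $12$ floors in $Z,$ and $\gamma$ permutes these floors evenly. Call a permutation special if it is a product of $4k$ disjoint transpositions for some $k\ge0.$ An element of $\Gamma_n$ which is supported in $Z$ and is special in each tower is balanced, as one sees by dividing the transpositions in each tower into two equal halves.

So it suffices to write an even permutation of at least $12$ letters as a product of a bounded number of special ones. It is a product of two elements of order at most two. Hence it has the form $t_1a_1a_2t_2,$ where $t_1,t_2$ are special and each of $a_1,a_2$ is a product of at most three transpositions. Then $a_1a_2$ lies in a copy of $\Alt(12).$ This finite group is simple, so it is generated by its special elements.
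\end{proof}

\section{Strong orbit equivalence}

Fix $(X,\phi)$ and $x\in X.$ We first work in an auxiliary \CA\ which models two parallel towers.

\begin{df}\label{DD}
The group $[[\phi]]$ acts on $\Z,$ viewed as the orbit of $x,$ by $gj=j+n_g(\phi^j(x)).$ It acts on $O=\Z\times\{1,-1\}$ through the first coordinate. Put $L=\{j\in\Z:j\le0\}.$ For $J\subset\Z$ put $\widetilde J=J\times\{1,-1\}.$ All intervals below are intervals of integers.

Let $\Alt(O)$ be the group of finitely supported even permutations of $O,$ let $\Omega=\{0,1\}^O$ and let
$$
D=C^*\Big(\big(\textstyle\bigoplus_O\Z/2\Z\big)\rtimes\Alt(O)\Big)=C(\Omega)\rtimes\Alt(O).
$$
Here the generator $z_p$ of the $p$-th copy of $\Z/2\Z$ is the function $\om\mapsto(-1)^{\om(p)}.$ For a finite set $P\subset O,$ denote by $D_P$ the group algebra of the finite group generated by $\Alt(P)$ and $\{z_p:p\in P\}.$ The action on $O$ induces an action of $[[\phi]]$ on $\Omega$ and an action $\af$ on $D,$ with $\af_g(D_P)=D_{gP}.$

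For a finitely supported function $a:O\to\R,$ define $\ell(a)\in C(\Omega)$ by
$$
\ell(a)(\om)=\pi\sum_p a(p)\om(p).
$$
Then $\af_g(\ell(a))=\ell(ga),$ where $(ga)(p)=a(g^{-1}p).$ For a finite set $J\subset\Z,$ put $z_J=\prod_{p\in\widetilde J}z_p.$ Finally, put $P_N=[-4N,-N-1]\times\{1,-1\}.$
\end{df}

The following is the Rokhlin type lemma that we need.

\begin{lem}\label{Rok}
Let $T\subset[[\phi]]$ be finite, let $m,r\ge1$ be integers and let $R,\dt>0.$ The following holds for all sufficiently large $N.$ Suppose that $a_1,\dots,a_r$ are real functions supported in $P_N,$ each with sum zero and bounded in absolute value by $R/N.$ Let
$$
E=\{\om\in\Omega:|\ell(a_n)(\om)|>\dt\ \text{for some}\ n\}.
$$
Then there are partial isometries $v_1,\dots,v_{m-1}\in D_{P_N}$ such that, for all $k$ and $l,$

{\rm (1)} $v_k^*v_k=1_E,$ and $v_k^*v_l=0$ if $k\ne l,$

{\rm (2)} $1_Ev_k=0,$ and

{\rm (3)} $v_k^*\af_g(v_l)=0$ for all $g\in T\setminus\{1\}.$
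\end{lem}

\begin{proof}
We may assume that $1\in T=T^{-1}.$ Put $P=P_N$ and $M=|P|=6N.$ We regard $E$ as a subset of $\{0,1\}^P,$ and write $[\om]\subset\Omega$ for the cylinder of $\om\in\{0,1\}^P.$ Let $\Omega_\nu\subset\{0,1\}^P$ be the set of configurations with exactly $\nu$ ones, and let $\mu_\nu$ be the uniform probability measure on it. The group $\Alt(P)$ is transitive on each $\Omega_\nu.$

We first estimate the size of $E.$ If $a$ is one of the given functions, then $\sum_{p\ne p'}a(p)a(p')=-\sum_pa(p)^2.$ Hence
$$
\int\ell(a)^2\,d\mu_\nu=\pi^2\Big(\frac{\nu}{M}-\frac{\nu(\nu-1)}{M(M-1)}\Big)\sum_pa(p)^2\le\frac{6\pi^2R^2}{N}.
$$
It follows that
\begin{equation}\label{e1}
\mu_\nu(E)\le\eta_N:=\frac{6\pi^2rR^2}{\dt^2N}\quad\text{for all }\nu.
\end{equation}
Since $a$ has sum zero, we also have $|\ell(a)|\le\pi R\min(\nu,M-\nu)/N$ on $\Omega_\nu.$ Call $\nu$ admissible if $E$ meets $\Omega_\nu.$ Then
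\begin{equation}\label{e2}
\min(\nu,M-\nu)\ge\dt N/(\pi R)\quad\text{for all admissible }\nu.
\end{equation}

Say that $\om,\om'\in\{0,1\}^P$ are adjacent if $g[\om]\cap[\om']\ne\emptyset$ for some $g\in T\setminus\{1\}.$ In that case $\om'(gp)=\om(p)$ whenever $p,gp\in P.$ Put $\Delta=4\max_{g\in T}|g|,$ so that $|P\setminus gP|\le\Delta$ for $g\in T.$ Each configuration is then adjacent to at most $|T|2^\Delta$ configurations, and the numbers of ones in adjacent configurations differ by at most $\Delta.$

We claim that, for large $N$ and admissible $\nu,$ at most half of the elements of $\Omega_\nu$ are adjacent to themselves. Fix $g\in T\setminus\{1\}.$ By minimality, the integers moved by $g$ occur with bounded gaps. So there is $c>0$ such that, for large $N,$ the set $P$ contains $n\ge cM$ disjoint two-point sets $\{p,gp\}.$ Let $\xi(\om)$ be the number of these pairs on which $\om$ is not constant. If $g[\om]$ meets $[\om],$ then $\xi(\om)=0.$ The probability that $\om$ is not constant on a given pair is $q=2\nu(M-\nu)/(M(M-1)).$ For two given pairs it is
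$$
\frac{4\nu(\nu-1)(M-\nu)(M-\nu-1)}{M(M-1)(M-2)(M-3)}\le q^2\,\frac{M(M-1)}{(M-2)(M-3)}.
$$
By Chebyshev's inequality,
$$
\mu_\nu(\xi=0)\le\frac1{nq}+\frac{M(M-1)}{(M-2)(M-3)}-1.
$$
Since $nq\ge c\min(\nu,M-\nu),$ it follows from (\ref{e2}) that this tends to zero uniformly over admissible $\nu.$ Summing over $g$ proves the claim.

Now go through the admissible $\nu$ in order of nondecreasing $|\Omega_\nu|.$ For each $\om\in E\cap\Omega_\nu$ and each $1\le k<m$ in turn, choose $\om^{(k)}\in\Omega_\nu\setminus E$ which is not adjacent to itself, and which is neither equal nor adjacent to an earlier choice. An earlier choice can interfere only if it lies in some $\Omega_{\nu'}$ with $|\nu'-\nu|\le\Delta,$ and then $|\Omega_{\nu'}|\le|\Omega_\nu|.$ By (\ref{e1}), the proportion of $\Omega_\nu$ which is excluded at any step is at most
$$
\tfrac12+\eta_N+(2\Delta+1)\,m\,\eta_N\,(1+|T|2^\Delta).
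$$
This is less than $1$ for large $N,$ so all the choices can be made. Take $t_{\om,k}\in\Alt(P)$ which carries $\om$ to $\om^{(k)},$ and put
$$
v_k=\sum_{\om\in E}t_{\om,k}1_{[\om]}.
$$
Then $v_k^*v_k=1_E$ and $v_kv_k^*=\sum_{\om\in E}1_{[\om^{(k)}]}.$ So (1), (2) and (3) hold.
\end{proof}

\begin{lem}\label{Cob}
Let $S\subset[[\phi]]$ be finite and let $\ep>0.$ There are an integer $K\ge1$ and a unitary $w\in D_{\widetilde{[-K,0]}}$ such that
$$
\|\af_s(w)-z_{sL\sd L}\,w\|<\ep\quad\text{for all }s\in S.
$$
\end{lem}

\begin{proof}
We may assume that $1\in S.$ Put $\dt=\min\{\ep/20,1/4\}.$ Since $[[\phi]]$ is amenable, it has a finite subset $F$ with $1\in F$ and $|sF\sd F|\le\dt^2|F|$ for all $s\in S.$ Put
$$
T=F^{-1}FF^{-1}\cup(SF)^{-1}(SF)\quad\text{and}\quad R=1+\max_{g\in T}|g|.
$$
Note that $S\cup F\subset T.$ Choose an integer $m\ge6\pi R/\dt.$ Then choose $N>2R$ so large that \ref{Rok} holds for these data and $r=|S||T|.$ Put $K=5N.$

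We first spread along the two towers. Define $f:O\to\R$ by
$$
f(j,\pm1)=\pm\min\{1,\max\{0,3+j/N\}\}.
$$
For $g\in[[\phi]],$ the function $gf-f$ is bounded by $|g|/N,$ vanishes unless $-3N-|g|\le j\le-2N+|g|,$ and has sum zero because of the signs. Put $b_g=\ell(gf-f).$ Then
\begin{equation}\label{e3}
b_{gh}=b_g+\af_g(b_h)\quad\text{for all }g,h,\qquad\|b_s\|\le6\pi R\le m\dt\quad\text{for }s\in S.
\end{equation}
Write $f=f_0+f_1,$ where $f_0=f1_{\widetilde L}.$ Then $f_0$ is finitely supported. The function $sf_1-f_1$ takes the values $\pm1$ on $\widetilde{sL\sd L}$ and vanishes elsewhere. So the unitary $w_0=\exp(i\ell(f_0))$ satisfies
\begin{equation}\label{e4}
\af_s(w_0)=z_{sL\sd L}\,w_0\,e^{ib_s}.
\end{equation}
It remains to remove the factor $e^{ib_s}.$ We will construct a unitary $W\in D_{\widetilde{[-K,0]}}$ such that
\begin{equation}\label{e5}
\af_s(W)\approx_{17\dt}We^{ib_s}\quad\text{for all }s\in S.
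\end{equation}
By (\ref{e4}), $w=w_0W^*$ will then be as required.

Define clopen subsets $E_0\subset E_1\subset E_2\subset E$ of $\Omega$ by
$$
E_0=\{\om:|b_s(\om)|>\dt\ \text{for some}\ s\in S\},\quad E_1=F^{-1}E_0,\quad E_2=FE_1,\quad E=F^{-1}E_2.
$$
The set $E$ is the one associated in \ref{Rok} with the functions $g(sf-f),$ where $g\in F^{-1}FF^{-1}$ and $s\in S.$ These functions are supported in $P_N,$ since $N>2R.$ Let $v_1,\dots,v_{m-1}$ be given by that lemma. Then the partial isometries $\af_h(v_k),$ for $h\in SF$ and $1\le k<m,$ have mutually orthogonal ranges. Put $V_0=1$ and
$$
V_k=|F|^{-1/2}\sum_{h\in F}\af_h(v_k)\,e^{-ikb_h/m},\qquad1\le k<m.
$$
For $k,l\ge1$ we have $V_k^*V_l=0$ if $k\ne l,$ and $V_k^*V_k=|F|^{-1}\sum_{h\in F}1_{hE}.$ Put $q=1_{E_2}.$ Since $E_2\subset hE$ for all $h\in F,$ we obtain
\begin{equation}\label{e6}
qV_k=0\quad\text{and}\quad V_k^*V_kq=q\qquad(k\ge1).
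\end{equation}
Let $V$ be the row $(V_0,\dots,V_{m-1}).$ Then $\|V\|^2\le2$ and $qV^*Vq=q1_m$ in $M_m(D).$

Fix $s\in S$ and put $d=\diag(e^{ikb_s/m})_{0\le k<m}.$ By (\ref{e3}), for $k\ge1,$
$$
\af_s(V_k)=|F|^{-1/2}\sum_{h\in sF}\af_h(v_k)\,e^{-ikb_h/m}\,e^{ikb_s/m}.
$$
By the orthogonality of the ranges,
\begin{equation}\label{e7}
\|\af_s(V)-Vd\|\le(|sF\sd F|/|F|)^{1/2}\le\dt.
\end{equation}

Next put $\theta=|F|^{-1}\sum_{h\in F}1_{hE_1}.$ This function equals $1$ on $E_0,$ vanishes outside $E_2,$ and satisfies $\|\af_s(\theta)-\theta\|\le\dt^2.$ Let $C\in M_m$ be the unitary which sends the $k$-th basis vector to the $(k-1)$-th, with indices modulo $m.$ Write $C=e^{iA}$ with $A=A^*$ and $\|A\|\le\pi.$ Define
$$
y=e^{i\theta A}-1\in M_m(C(\Omega))\quad\text{and}\quad W=1+VyV^*.
$$
Since $y=qyq$ and $qV^*Vq=q1_m,$ the element $W$ is a unitary. It does not depend on $s.$ It involves only coordinates in $\bigcup_{h\in F}hP_N,$ so it lies in $D_{\widetilde{[-K,0]}}.$

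We have $\|y\|\le2$ and $\|\af_s(y)-y\|\le\pi\dt^2\le\dt.$ Together with (\ref{e7}), this gives
\begin{equation}\label{e8}
\af_s(W)\approx_{8\dt}1+Vdyd^*V^*.
\end{equation}
Put $d_0=\diag(e^{ib_s},1,\dots,1).$ At a point of $E_0$ we have $1+y=C,$ and
$$
dCd^*=e^{-ib_s/m}\,Cd_0,
$$
where $|b_s|/m\le\dt$ by (\ref{e3}). At a point outside $E_0,$ both $d$ and $d_0$ are within $\dt$ of $1.$ Therefore $d(1+y)d^*\approx_{3\dt}(1+y)d_0.$ Since $V(d_0-1)V^*=e^{ib_s}-1,$ it follows from (\ref{e8}) that
$$
\af_s(W)\approx_{14\dt}e^{ib_s}+Vyd_0V^*.
$$
The entry of the column $d_0V^*-V^*e^{ib_s}$ with index $0$ vanishes. By (\ref{e6}), its other entries are $V_k^*(1-q)(1-e^{ib_s}).$ As $|b_s|\le\dt$ outside $E_2,$ this column has norm at most $\dt.$ Since $\|Vy\|\le3,$ we conclude that
$$
\af_s(W)\approx_{17\dt}e^{ib_s}+VyV^*e^{ib_s}=We^{ib_s}.
$$
This proves (\ref{e5}).
\end{proof}

We now return to full groups. The next lemma says that a change of the homeomorphism near $x$ by an element of $\Gamma'$ is approximately implemented by a unitary. It is important that $Z$ does not depend on the change.

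\begin{lem}\label{Berg}
Let $S\subset[[\phi]]$ be finite and let $\ep>0.$ The following holds for every sufficiently small clopen neighborhood $Z$ of $x.$ Let $\psi$ be a minimal homeomorphism of $X$ with $\Gamma\subset[[\psi]],$ let $\chi\in[[\psi]]\cap\Hc(\phi,Z),$ and let $\gamma\in\Gamma'$ be supported in $Z.$ Then $g^\chi,g^{\chi\gamma}\in[[\psi]]$ for $g\in S,$ and there is a unitary $v\in C^*(\Gamma')$ such that, in $C^*([[\psi]]),$
$$
\|vg^\chi v^*-g^{\chi\gamma}\|<\ep\quad\text{for all }g\in S.
$$
\end{lem}

\begin{proof}
Let $K$ and $w$ be given by \ref{Cob} for $S$ and $\ep/r_0.$ Put $R=1+\max_{g\in S}|g|.$ We may assume that $K\ge R.$ Let $Z$ be so small that \ref{Mult} holds for $S,$ that the sets $Z_j=\phi^j(Z),$ $|j|\le K+R,$ are mutually disjoint, and that each $n_g$ ($g\in S$) is constant on each of them. The first assertion follows from \ref{Mult}.

The set $[[\psi]]\cap\Hc(\phi,Z)$ is closed under right multiplication by elements of $\Gamma$ supported in $Z.$ So, by \ref{Bal}, it suffices to obtain the error $\ep/r_0$ when $\gamma=z=z^+\cdot cz^+c^{-1}$ is balanced in $Z.$

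For $|j|\le K+R$ we have $\chi^j(Z)=Z_j,$ and $\chi^j=\phi^j$ on $Z$ if also $j\le0.$ Put $Q=\widetilde{[-K-R,K+R]}.$ For $p\in Q,$ define $\iota_p:Z^+\to X$ by
$$
\iota_{(j,1)}=\chi^j|_{Z^+}\quad\text{and}\quad\iota_{(j,-1)}=\chi^jc|_{Z^+}.
$$
These maps have disjoint clopen images. Let $z_p$ act as $\iota_pz^+\iota_p^{-1}$ on the image of $\iota_p,$ and let $t\in\Alt(Q)$ act by $\iota_p(y)\mapsto\iota_{tp}(y).$ All other points are fixed. This defines a unital homomorphism $\rho:D_Q\to C^*([[\psi]]).$

Let $p\in\widetilde{[-K,0]}.$ By \ref{Ext}, $\iota_p$ is the restriction of an element of $\Gamma.$ So $\rho(z_p)\in\Gamma'.$ Moreover all permutations of $\widetilde{[-K,0]}$ act by elements of $\Gamma,$ so the even ones act by elements of $\Gamma'.$ Hence $v=\rho(w)$ belongs to $C^*(\Gamma').$ For the same $p$ and for $g\in S$ we have $g^\chi\iota_p=\iota_{gp}.$ Therefore
\begin{equation}\label{e9}
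g^\chi v(g^\chi)^{-1}=\rho(\af_g(w)).
\end{equation}

We claim that
\begin{equation}\label{e10}
g^{\chi z}=\rho(z_{gL\sd L})\,g^\chi\quad\text{for all }g\in S.
\end{equation}
Note that $\rho(z_J)=\prod_{j\in J}\chi^jz\chi^{-j}.$ Put $\kappa(j)=0$ for $j\le0$ and $\kappa(j)=1$ for $j>0.$ For $y\in Z$ and $|j|\le2R$ we have $(\chi z)^j(y)=\chi^jz^{\kappa(j)}(y).$ So, for $|j|\le R,$
$$
g^{\chi z}(\chi^j(y))=\chi^{gj}z^{\kappa(gj)+\kappa(j)}(y)\quad\text{and}\quad g^\chi(\chi^j(y))=\chi^{gj}(y).
$$
The exponent of $z$ is odd exactly when $gj\in gL\sd L.$ Thus (\ref{e10}) holds on $\bigcup_{|j|\le R}Z_j.$ Outside this set, $g^{\chi z}$ and $g^\chi$ both agree with $g.$ The support of $\rho(z_{gL\sd L})$ lies in the image of this set under $g^\chi,$ because $L\sd g^{-1}L\subset[-R,R].$ The claim follows.

By (\ref{e9}), (\ref{e10}) and the choice of $w,$
$$
\|g^{\chi z}v-vg^\chi\|=\|\rho(z_{gL\sd L}\,\af_g(w)-w)\|<\ep/r_0.\qedhere
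$$
\end{proof}

\begin{thm}\label{TM}
Let $(X,\phi)$ and $(Y,\psi)$ be strongly orbit equivalent Cantor minimal systems. Then
$$
C^*([[\phi]])\cong C^*([[\psi]])\quad\text{and}\quad C^*([[\phi]]')\cong C^*([[\psi]]').
$$
\end{thm}

\begin{proof}
By \ref{Model}, we may assume that $X=Y,$ that $\phi(x)=\psi(x),$ and that the two systems have the same group $\Gamma.$ Choose increasing finite sets $S_n$ and $T_n$ with unions $[[\phi]]$ and $[[\psi]].$ Choose clopen sets $Z_n$ decreasing to $\{x\}$ such that \ref{Berg} holds with $Z=Z_n$ both for $(\phi,S_n,2^{-n})$ and for $(\psi,T_n,2^{-n}).$

The homeomorphism $\psi^{-1}\phi$ fixes $x.$ By \ref{Ext}(1), it agrees with an element of $\Gamma$ near every other point, and so does its inverse. By \ref{Ext}(2), there are $\gamma_n,\eta_n\in\Gamma'$ such that
$$
\phi_n:=\psi\gamma_n\in\Hc(\phi,Z_n)\quad\text{and}\quad\psi_n:=\phi\eta_n\in\Hc(\psi,Z_n).
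$$
Define $\Phi_n:S_n\to[[\psi]]$ by $\Phi_n(g)=g^{\phi_n}.$ Define $\Psi_n:T_n\to[[\phi]]$ by $\Psi_n(h)=h^{\psi_n},$ where \ref{DT} is applied to $\psi.$

We have $\phi_{n+1}=\phi_n\gamma_n^{-1}\gamma_{n+1},$ and $\gamma_n^{-1}\gamma_{n+1}\in\Gamma'$ is supported in $Z_n.$ By \ref{Berg}, we can choose unitaries $u_n\in C^*(\Gamma')$ inductively so that
$$
\|u_{n+1}\Phi_{n+1}(g)u_{n+1}^*-u_n\Phi_n(g)u_n^*\|<2^{-n}\quad\text{for all }g\in S_n.
$$
Put $\Phi(g)=\lim_nu_n\Phi_n(g)u_n^*.$ By \ref{Mult}, $\Phi$ is multiplicative. So it extends to a unital homomorphism $\Phi:C^*([[\phi]])\to C^*([[\psi]]).$ If $g$ is a product of commutators, then so is $\Phi_n(g)$ for large $n.$ Hence $\Phi$ maps $C^*([[\phi]]')$ into $C^*([[\psi]]').$ In the same way we obtain unitaries $v_n\in C^*(\Gamma')$ and a unital homomorphism
$$
\Psi:C^*([[\psi]])\to C^*([[\phi]]),\qquad\Psi(h)=\lim_nv_n\Psi_n(h)v_n^*,
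$$
which maps $C^*([[\psi]]')$ into $C^*([[\phi]]').$

We now show that $\Psi\circ\Phi$ is approximately inner. Fix $n,$ and let $k\ge n$ be large. Then $\Phi_n(S_n)\subset T_k.$ By \ref{Mult} applied to $\psi,$
$$
\chi:=\Psi_k(\phi_n)=\Psi_k(\psi)\Psi_k(\gamma_n)=\psi_k\gamma_n=\phi\eta_k\gamma_n,
$$
and $\Psi_k(\phi_n^j)=\chi^j$ for $|j|\le\max_{g\in S_n}|g|.$ Since $\psi$ has no periodic points, the point $\Psi_k(h)(y)$ depends only on $y$ and $h(y).$ It follows that
$$
\Psi_k(\Phi_n(g))=g^\chi\quad\text{for all }g\in S_n.
$$
The set $\gamma_n(Z_n)=\psi^{-1}\phi(Z_n)$ is a neighborhood of $x,$ so we may assume that it contains $Z_k.$ For $y\notin Z_n$ we then have $\chi(y)=\psi\gamma_n(y)=\phi(y).$ Thus $\eta_k\gamma_n\in\Gamma'$ is supported in $Z_n.$ Apply \ref{Berg} in $[[\phi]]$ to the pair $\phi,$ $\phi\eta_k\gamma_n.$ We obtain a unitary $v\in C^*(\Gamma')$ with $g^\chi\approx_{2^{-n}}vgv^*$ for $g\in S_n.$ Put $u=\Psi(u_n)v_k.$ For $g\in S_n,$
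$$
\Psi(\Phi(g))\approx_{2^{1-n}}\Psi(u_n)\Psi(\Phi_n(g))\Psi(u_n)^*\approx_{2^{1-k}}ug^\chi u^*\approx_{2^{-n}}(uv)g(uv)^*.
$$
So $\Psi\circ\Phi$ is approximately inner, by unitaries which lie in $C^*([[\phi]]').$ By symmetry, $\Phi\circ\Psi$ is approximately inner, by unitaries which lie in $C^*([[\psi]]').$

Two separable unital \CA s are isomorphic if there are unital homomorphisms in both directions whose compositions are approximately inner (Elliott's intertwining argument, \cite[Corollary 2.3.4]{R}). This applies to $\Phi$ and $\Psi,$ and also to their restrictions to the \CA s of the commutator subgroups.
\end{proof}

Lemma \ref{Berg} also gives an analogue for full groups of the approximation by circle algebras in \cite{Pu} and \cite{Lin}.

\begin{prop}\label{ASH}
Let $(X,\phi)$ be a Cantor minimal system and let $H$ be $[[\phi]]$ or $[[\phi]]'.$ For every finite set $S\subset H$ and every $\ep>0$ there are a virtually abelian subgroup $\Lambda\subset H$ and a unitary $v\in C^*(H)$ such that ${\rm dist}(vgv^*,\Lambda)<\ep$ for all $g\in S.$ In particular, $C^*(H)$ is locally subhomogeneous.
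\end{prop}

\begin{proof}
Let $Z$ be as in \ref{Berg}. By \ref{Mult}, we may assume that $g^\chi\in H$ for all $g\in S$ and $\chi\in[[\phi]]\cap\Hc(\phi,Z).$ Take a Kakutani--Rokhlin partition with roof $Z$ such that each $n_g$ ($g\in S$) is constant on each floor. Let $c$ agree with $\phi$ outside $Z$ and send the top floor of each tower down to its bottom floor. By \ref{Ext}, $c\in\Gamma.$ The map $t=c^{-1}\phi$ is supported in $Z.$ Let $U$ be the top floor which contains $t(x).$ By \ref{Ext}, the restriction of $t^{-1}$ to $X\setminus U$ extends to some $\gamma\in\Gamma',$ and $\gamma$ is supported in $Z.$

Since $t\gamma$ is supported in $U,$ the homeomorphism $\chi=\phi\gamma=ct\gamma$ permutes the floors of each tower cyclically. Let $\Lambda$ consist of the elements of $H$ which agree with a power of $\chi$ on each floor. Those which preserve every floor form an abelian subgroup of finite index. As $g^\chi\in\Lambda$ for $g\in S,$ the result follows from \ref{Berg}.
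\end{proof}

\section{The dimension group}

We now ask how much of $(X,\phi)$ can be recovered from the group \CA.

Let $u\in A_\phi$ be the unitary with $u1_Uu^*=1_{\phi(U)}$ for clopen $U.$ Define a unitary representation $\sigma$ of $[[\phi]]$ in $A_\phi$ by
$$
\sigma(g)=\sum_ku^k1_{\{n_g=k\}}.
$$
For each orbit $\mathcal O$ of $\phi,$ the simple algebra $A_\phi$ acts faithfully on $\ell^2(\mathcal O),$ and there $\sigma$ is the permutation representation. Long intervals in $\mathcal O$ give almost invariant vectors, so $\sigma$ weakly contains the trivial representation. Let $B_\phi=\sigma(C^*([[\phi]])),$ and let $I_\phi\subset B_\phi$ be the kernel of the character which sends every $\sigma(g)$ to $1.$

\begin{thm}[\cite{Sc}]\label{Scar}
One has $\sigma(C^*([[\phi]]'))=B_\phi,$ and $I_\phi$ is a hereditary $C^*$-subalgebra of $A_\phi.$
\end{thm}

In particular, $I_\phi$ is simple. It is an essential ideal of $B_\phi,$ since it contains $1-u,$ which has dense range on $\ell^2(\mathcal O).$ So the only ideals of $B_\phi$ are $0,$ $I_\phi$ and $B_\phi.$ The next lemma will allow us to recognize this quotient inside the group \CA.

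\begin{lem}\label{Weak}
Let $H$ be $[[\phi]]$ or $[[\phi]]',$ and let $\rho$ be a unitary representation of $H$ which is not trivial on $[[\phi]]'.$ Then $\zeta\otimes\sigma|_H\prec\rho$ for some homomorphism $\zeta:H\to\T.$
\end{lem}

\begin{proof}
Put $G=[[\phi]]'.$ Each group $G_U$ of \ref{FG} contains a copy of $\Alt(5),$ which permutes five small clopen subsets of $U.$ Call a tuple $(U_1,\dots,U_n)$ of disjoint nonempty clopen sets active if
\begin{equation}\label{e11}
\rho\big((1-g_1)(1-g_2)\cdots(1-g_n)\big)\ne0
\end{equation}
for some $g_k\in G_{U_k}.$ The groups $G_{U_k}$ commute with each other. So, when the other entries are fixed, the elements $g_k$ for which the product vanishes form a normal subgroup of $G_{U_k}.$ By simplicity, for an active tuple (\ref{e11}) holds for all choices of $g_k\ne1.$

It follows that activity is not affected by shrinking or enlarging the sets. Any two $n$-tuples can be shrunk so that all $2n$ sets are disjoint, and they then have a common enlargement. Thus activity depends only on $n.$ By assumption, $n=1$ is active. We consider two cases.

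Suppose first that every $n$ is active. Let $S\subset H\setminus\{1\}$ be finite. Choose nonempty clopen sets $U_g$ ($g\in S$) such that all the sets $U_g$ and $g(U_g)$ are mutually disjoint. Choose a copy $C_g\subset G_{U_g}$ of $\Alt(5)$ and an involution $t_g\in C_g.$ By (\ref{e11}), the restriction of $\rho$ to $\prod_{g\in S}(C_g\times gC_gg^{-1})$ has an irreducible subrepresentation all of whose tensor factors are nontrivial. In a nontrivial irreducible representation of $\Alt(5),$ an involution has both eigenvalues $1$ and $-1.$ So there is a unit vector $\xi$ with
$$
\rho(t_g)\xi=-\xi\quad\text{and}\quad\rho(gt_gg^{-1})\xi=\xi\quad\text{for all }g\in S.
$$
Then $\rho(g)\xi$ and $\xi$ lie in different eigenspaces of $\rho(gt_gg^{-1}),$ so $\langle\rho(g)\xi,\xi\rangle=0$ for $g\in S.$ Hence $\rho$ weakly contains the regular representation. Since $H$ is amenable, $\sigma|_H\prec\rho.$

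Otherwise there is $n\ge1$ such that $n$ is active and $n+1$ is not. Choose points $y_1,\dots,y_n$ in distinct orbits $\mathcal O_1,\dots,\mathcal O_n,$ and let $H_0\subset H$ be the subgroup which fixes all of them. Let $S\subset H$ be finite. Choose disjoint clopen neighborhoods $U_k$ of $y_k,$ with $U_0=X\setminus\bigcup_{k\ge1}U_k$ nonempty, so small that each $g\in S$ either fixes $U_k$ pointwise or maps it into $U_0.$ Choose involutions $t_k\in G_{U_k}$ and a unit vector $\xi$ with $\rho(t_k)\xi=-\xi$ for $1\le k\le n.$ Since $n+1$ is not active, $G_{U_0}$ fixes $\xi.$

If $g\in S\setminus H_0,$ then $gt_kg^{-1}\in G_{U_0}$ for some $k,$ so $\langle\rho(g)\xi,\xi\rangle=0$ as before. If $g\in S\cap H_0\cap G,$ then $g\in G_{U_0},$ so $\langle\rho(g)\xi,\xi\rangle=1.$ Let $S$ increase to $H$ and take a cluster point of these vector states. We obtain a positive definite function which vanishes outside $H_0,$ equals $1$ on $H_0\cap G,$ and whose GNS representation is weakly contained in $\rho.$ This representation is induced from a representation of $H_0$ which factors through $H_0/(H_0\cap G).$ The latter is a subgroup of the abelian group $H/G.$ So the inducing representation weakly contains $\zeta|_{H_0}$ for some homomorphism $\zeta:H\to\T.$ By continuity of induction,
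$$
\zeta\otimes\ell^2(H/H_0)\prec\rho.
$$
Using $3$-cycles of small clopen sets, one sees that $G$ is transitive on $\mathcal O_1\times\cdots\times\mathcal O_n.$ So $\ell^2(H/H_0)=\bigotimes_k\ell^2(\mathcal O_k).$ Each factor is weakly equivalent to $\sigma|_H$ and weakly contains the trivial representation. Hence $\zeta\otimes\sigma|_H\prec\rho.$
\end{proof}

\begin{thm}\label{TC}
Let $(X,\phi)$ and $(Y,\psi)$ be Cantor minimal systems. Suppose that $C^*([[\phi]])\cong C^*([[\psi]])$ or that $C^*([[\phi]]')\cong C^*([[\psi]]').$ Then there is an order isomorphism $\beta:K^0(X,\phi)\to K^0(Y,\psi)$ such that
$$
\beta([1_X])-[1_Y]\in\Inf(Y,\psi).
$$
\end{thm}

\begin{proof}
Let $H$ be $[[\phi]]$ or $[[\phi]]',$ according to the case. By the hypothesis and \ref{Scar}, there is a surjection $\rho:C^*(H)\to B_\psi.$ Since $B_\psi$ is not commutative, $\rho$ is not trivial on $[[\phi]]'.$ By \ref{Weak}, $B_\psi$ maps onto $(\zeta\otimes\sigma)(C^*(H))=B_\phi.$ All proper quotients of $B_\psi$ are commutative and $B_\phi$ is not, so this map is an isomorphism. Its inverse restricts to an isomorphism $\theta:I_\phi\to I_\psi.$

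The hereditary subalgebras $I_\phi\subset A_\phi$ and $I_\psi\subset A_\psi$ are full. So, by \cite{Br}, the inclusions induce order isomorphisms on $K_0.$ Let $\beta$ be the order isomorphism induced by $\theta.$

Let $\tau$ be a tracial state on $A_\psi.$ The spectral measure of $u$ with respect to $\tau$ is Haar measure, and $f(u)\in I_\psi$ for every $f\in C(\T)$ with $f(1)=0.$ So $\tau|_{I_\psi}$ has norm one, and $\tau\circ\theta$ is a tracial state on $I_\phi.$ Since $I_\phi$ is a full hereditary subalgebra of the unital algebra $A_\phi,$ this state extends to a finite trace $\tau_1$ on $A_\phi.$ By the same argument, $\|\tau_1\|=\|\tau_1|_{I_\phi}\|=1.$ Therefore
$$
\tau_*(\beta([1_X]))=(\tau_1)_*([1_X])=1=\tau_*([1_Y]).
$$
As $\tau$ was arbitrary, $\beta([1_X])-[1_Y]$ is infinitesimal.
\end{proof}

Theorems \ref{TM} and \ref{TC} together give our answer to {\bf P1}.

\begin{thm}\label{TF}
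For Cantor minimal systems $(X,\phi)$ and $(Y,\psi),$ consider the following conditions.
\begin{itemize}
\item[{\rm (1)}] The systems are strongly orbit equivalent, or equivalently, $A_\phi\cong A_\psi.$
\item[{\rm (2)}] $C^*([[\phi]])\cong C^*([[\psi]]).$
\item[{\rm (3)}] $C^*([[\phi]]')\cong C^*([[\psi]]').$
\item[{\rm (4)}] There is an order isomorphism $\beta:K^0(X,\phi)\to K^0(Y,\psi)$ such that $\beta([1_X])-[1_Y]$ is infinitesimal.
\end{itemize}
Then {\rm (1)} implies {\rm (2)} and {\rm (3)}, each of these implies {\rm (4)}, and {\rm (4)} implies orbit equivalence.

All four conditions are equivalent if $\Inf(X,\phi)=0.$ More generally, they are equivalent if $\Inf(X,\phi)$ is divisible, or if some homomorphism $K^0(X,\phi)\to\Z$ vanishes on $\Inf(X,\phi)$ and sends $[1_X]$ to $1.$
\end{thm}

\begin{proof}
The first part follows from \ref{TM}, \ref{TC} and \ref{GPS}. Suppose that (4) holds. Then $a=\beta^{-1}([1_Y])-[1_X]$ is infinitesimal. Under either additional hypothesis there is a homomorphism $\lambda:K^0(X,\phi)\to\Inf(X,\phi)$ which vanishes on $\Inf(X,\phi)$ and sends $[1_X]$ to $a.$ The map ${\rm id}+\lambda$ has inverse ${\rm id}-\lambda$ and preserves all integrals, so it is an order automorphism. Now $\beta\circ({\rm id}+\lambda)$ preserves the order unit, and (1) follows from \ref{GPS}.
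\end{proof}

\begin{rem}
Odometers and Sturmian subshifts have no nonzero infinitesimals. The Sturmian subshift of angle $t$ has dimension group $\Z+t\Z\subset\R,$ with unit $1.$ So the finitely generated simple groups attached to the angles $t$ and $t'$ have isomorphic \CA s if and only if $t\equiv\pm t'\pmod 1.$ Without a hypothesis on the infinitesimals, we do not know whether (2) or (3) implies (1), or whether (4) implies (2) or (3).
\end{rem}

\begin{cor}\label{C1}
Let $(X,\phi)$ be any Cantor minimal system. There are continuum many mutually non-isomorphic finitely generated simple amenable groups whose \CA s are isomorphic to $C^*([[\phi]]').$ There are also continuum many mutually non-isomorphic topological full groups whose \CA s are isomorphic to $C^*([[\phi]]).$
\end{cor}

\begin{proof}
By \cite{Su}, for every $0<h<\infty$ there is a minimal subshift $\psi_h$ of entropy $h$ which is strongly orbit equivalent to $\phi.$ No two of these subshifts are flip conjugate. So, by \cite{GPS2} and \cite{BM}, the groups $[[\psi_h]]$ are mutually non-isomorphic, and so are the groups $[[\psi_h]]'.$ Now apply \ref{FG} and \ref{TM}.
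\end{proof}

\end{document}
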